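\documentclass[11pt,leqno,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.7cm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}
\def\C{{\mathbb C}}\def\Z{{\mathbb Z}}\def\N{{\mathbb N}}\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}\def\PP{{\mathbb P}}\def\DD{{\mathbb D}}\def\BB{{\mathbb B}}
\def\cO{{\mathcal O}}\def\cE{{\mathcal E}}\def\cD{{\mathcal D}}\def\cL{{\mathcal L}}
\def\fm{{\mathfrak m}}\def\fp{{\mathfrak p}}\def\fc{{\mathfrak c}}\def\fa{{\mathfrak a}}
\def\Spec{{\rm Spec}\,}\def\Frac{{\rm Frac}\,}\def\hgt{{\rm ht}\,}\def\ex{{\rm ex}}
\def\ol{\overline}

\title{Quadratic forms over complex dagger affinoid algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

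\begin{document}
\maketitle

\section*{Abstract}

Let $A$ be a dagger affinoid algebra over $\C$ which is a domain of dimension $n$. We prove that every quadratic form in more than $2^n$ variables over $A$ has a non-trivial zero, and that this bound is optimal. More generally, a finitely generated extension of $\Frac A$ of transcendence degree $m$ has $u$-invariant $2^{n+m}$. Hence the Tsen--Lang bound for quadratic forms holds for meromorphic functions on compact Stein sets of any dimension. We attach to the form a semistable model over $A$, find zeros of the model at finitely many points, and extend them stratum by stratum with the Oka principle.

\section*{Notation}

\begin{itemize}
\item $u(F)$ is the supremum of the dimensions of the anisotropic quadratic forms over a field $F$.
\item Base rings are Noetherian and contain $\Q$. The letter $k$ denotes an algebraically closed field.
\item $W$ denotes the algebra of germs of holomorphic functions along a closed polydisk. A \emph{$\C$-dagger affinoid algebra} is a quotient $A$ of some $W$, cf.\ \cite{Ba}. Thus $A=\cO_S(K)$, where $S$ is an analytic subspace of a neighborhood of the polydisk and $K$ is the part of $S$ in the polydisk. Finite $A$-modules are identified with germs of coherent sheaves along $K$.
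\item An \emph{admissible} ring is a quotient of a localization of a polynomial ring over $W$. These polynomial rings are regular Noetherian \cite{Fr} and satisfy the Jacobian criterion, so admissible rings are excellent \cite[\S40]{Ma}.
\end{itemize}

\section{Introduction}

The purpose of this paper is to show that complex dagger affinoid algebras obey the same sharp bound for quadratic forms as algebras of finite type over $\C$.

Bambozzi \cite{Ba} proposed these algebras as the archimedean counterpart of Tate's affinoid algebras. They are Noetherian, and their spectra are compact Stein sets. It is natural to ask whether their resemblance to finitely generated algebras extends to Diophantine properties. The model here is the theorem of Tsen and Lang \cite{La}, by which a function field in $n$ variables over $\C$ has $u$-invariant $2^n$. Its proof counts coefficients of polynomials, and this cannot be done with holomorphic functions.

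The earlier results known to us concern small dimensions or cohomology. Power series in two variables were treated by Choi, Dai, Lam and Reznick \cite{CDLR}, and in three variables by Hu \cite{Hu}. Mehmeti \cite{Me} bounded the $u$-invariant for non-archimedean analytic curves. The closest work is due to Benoist. He proved that the meromorphic functions on a connected compact Stein subset of a normal space of dimension $n$ form a field of cohomological dimension $n$ \cite{Be1}. For Stein surfaces he solved the period-index problem and applied it to the $u$-invariant \cite{Be2}. The cohomological dimension of a field does not bound its $u$-invariant in general. Our result is the following.

\begin{thm}\label{main}
Let $A$ be a $\C$-dagger affinoid algebra which is a domain of dimension $n$, and let $F$ be a finitely generated extension of $\Frac A$ of transcendence degree $m$. Then $u(F)=2^{n+m}$.
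\end{thm}

There is no hypothesis on the singularities of $A$ or of the coefficients of the form, and the zero is found on the whole compact set $K$.

We now describe the sections. In section \ref{sec:systems} we view a diagonal form, restricted to a lattice, as a system of quadratic equations. We call the system semistable when passing to a sublattice removes few equations compared with the number of unknowns lost. The permitted ratio doubles with each dimension, and this is the origin of the number $2^n$. The notion is modelled on the minimized systems used by Heath-Brown \cite{HB} over $p$-adic fields; see also Leep \cite{Le}.

In section \ref{sec:models} we construct one lattice over $A$ which is semistable at all non-maximal primes. The difficulty is that a destabilizing sublattice need not be defined over the residue field. We therefore work first on a resolution, where it can be chosen monomial, and then take direct images. The slicing argument in this step is adapted from Green \cite{Gr}.

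Section \ref{sec:zeros} studies the zeros of a semistable system. We use a topological form of the classical estimate by Gauss sums, in the spirit of \cite{BS}. With integral coefficients this estimate also bounds multiplicities, and that gives zeros to which the implicit function theorem applies.

In section \ref{sec:oka} we prove that the smooth zeros satisfy the Oka principle. We smooth combs with conjugate teeth, an idea of Koll\'ar \cite{Ko}, and apply a criterion of Kusakabe \cite{Ku}. For a single variety, the Oka property has recently been derived from rational curves by An, Du, Guo, Wang and Xie \cite{AD}. We need families of non-compact varieties and give a direct argument. Section \ref{sec:global} contains the proof of theorem \ref{main}. An addendum gives consequences and says what is not proved.

\section{Quadratic systems}\label{sec:systems}

In this section we define semistability. The main result is that semistability on the punctured spectrum of a local ring implies the same inequality at the closed point, with twice the ratio and an additive constant. We fix an integer $N\ge1$.

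\begin{defn}
A \emph{system} over a ring $R$ consists of finite $R$-modules $E_1,\dots,E_N,D$ and symmetric bilinear maps $B_i:E_i\times E_i\to D$ whose values together generate $D$. We put $E=\bigoplus E_i$, write $B$ for the orthogonal sum of the $B_i$, and put $q(z)=B(z,z)$. A subgroup of $E$ is \emph{split} if it is a direct sum of subgroups of the $E_i$.
\end{defn}

Base change is defined by tensor product, and systems of coherent sheaves are defined likewise. We write $B(E',E'')$ for the span of the values of $B$ on $E'\times E''$.

Let $(R,\fm)$ be a complete local ring with coefficient field $k$. For a split submodule $E'\subset E$ of finite colength put
\[ a(E')=\dim_kE/E',\qquad b(E')=\dim_kD/B(E',E'). \]

\begin{defn}
The system is \emph{$(\theta,C)$-bounded} if $b(E')\le\theta a(E')+C$ for all such $E'$. It is \emph{$\theta$-semistable} if it is $(\theta,0)$-bounded.
\end{defn}

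A submodule of colength $a$ contains $\fm^aE$. So the $E'$ with $a(E')=a$ and $b(E')\ge b$ form a projective scheme. In particular, both notions are preserved by extension of $k$. They are also preserved by base change to a quotient of $R$.

\begin{lemma}\label{subspaces}
Let $R$ be a finite dimensional $k$-algebra. Consider a system over $R$ which is $\theta$-semistable over each local factor. Then $b(E')\le\theta a(E')$ for every split $k$-subspace $E'$.
\end{lemma}
\begin{proof}
The connected commutative group $R^\times$ acts on split subspaces and preserves $a$ and $b$. By Borel's fixed point theorem, if some subspace violates the inequality, then a fixed one does. A fixed subspace is a submodule, so it decomposes along the local factors.
\end{proof}

We return to a complete local $R$. Given $t\in\fm$ and $E'$, put
\[ E^{(j)}=(E':t^j),\quad a_j=\dim E/(E^{(j)}+tE),\quad \beta(j,l)=\dim D/\big(B(E^{(j)},E^{(j)})+t^lD\big). \]
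The $a_j$ are non-increasing and have sum $a(E')$. Moreover $t^{2j}B(E^{(j)},E^{(j)})\subset B(E',E')$. Filter $D$ by the powers of $t$. For any partition of $\N$ into intervals $[j,j+l)$ we obtain
\begin{equation}\label{slice}
\dim D\Big/\sum_{i\ge0}t^iB(E^{(i)},E^{(i)})\le\sum\beta(j,l),\qquad b(E')\le2\sum\beta(j,l),
\end{equation}
where the sums of the $\beta(j,l)$ run over the intervals. Taking all $l=1$ gives the \emph{doubling rule}: if the system is $\theta$-semistable modulo $t$, then it is $2\theta$-semistable.

\begin{defn}
Fix positive numbers $(\theta_h)_{h\ge0}$ with $\theta_{h+1}>2\theta_h$. The \emph{germ} of a system at a prime $\fp$ is its base change to the completion of the strict henselization at $\fp$. The system is \emph{good} at $\fp$ if its germ is $\theta_{\hgt\fp}$-semistable.
\end{defn}

\begin{lemma}\label{ascent}
Let $R\to R'$ be a regular homomorphism and let $\fp'$ lie over $\fp$. If a system is good at $\fp$, then its base change is good at $\fp'$.
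\end{lemma}
\begin{proof}
Divide the germ at $\fp'$ by $\hgt\fp'-\hgt\fp$ regular parameters of the fibre. The result is obtained from the germ at $\fp$ by extending the coefficient field. Now apply the doubling rule.
\end{proof}

We need the next result in families. The \emph{geometric fibres} of a system over $\Lambda[[x]]$, where $x=(x_1,\dots,x_e)$, are its base changes to $k[[x]]$ for homomorphisms $\Lambda\to k$.

\begin{prop}\label{bounded}
Let $\Lambda$ be a domain and $h\ge1$. Consider a system over $\Lambda[[x]]$. Suppose that its geometric generic fibre is a system over a quotient $R$ of $k[[x]]$ of dimension at most $h$, good at the non-maximal primes of $R$. Then there are a constant $C$ and a non-empty open set $U\subset\Spec\Lambda$ as follows. In each geometric fibre over $U$ there is a linear form $t$ such that every split $E'$ of finite colength admits a partition with
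\[ \sum\beta(j,l)\le\theta_{h-1}a(E')+C. \]
In particular these fibres are $(2\theta_{h-1},2C)$-bounded.
\end{prop}
\begin{proof}
We use induction on $h$. Replace $\Lambda$ by $\Lambda[u_1,\dots,u_e,u_1^{-1}]$ and take $t=\sum u_ix_i$; at the end the $u_i$ are given general values. We use $t$ as a coordinate and write $x$ for the remaining ones.

The punctured spectrum of a generic hyperplane section of $R$ is essentially smooth over the punctured spectrum of $R$. By lemma \ref{ascent}, the hypothesis therefore holds modulo $t$ with $h-1$ in place of $h$. After shrinking $\Spec\Lambda$, the fibres modulo $t$ are $(2\theta_{h-2},C_0)$-bounded if $h\ge2$, and have bounded length if $h=1$. In both cases there is $a_*$ such that $\beta(j,1)\le\theta_{h-1}a_j$ whenever $a_j>a_*$. For these $j$, and for those with $a_j=0$, we use intervals of length one.

The remaining $j$ form at most $a_*$ intervals $[j,j+l)$, on each of which $a_j$ has a constant value $a$. On such an interval $E/(E^{(j)}+t^lE)$ is free of rank $a$ over $k[t]/(t^l)$. It suffices to show that
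\begin{equation}\label{thin}
\beta(j,l)\le\theta_{h-1}al+C_1
\end{equation}
with $C_1$ independent of $l$, of $E'$ and of the fibre.

We parametrize these free quotients. There are finitely many choices for the ranks of the $N$ summands, which we fix. A quotient is then given by commuting block matrices representing the $x_i$, and by the images of generators of $E$. Take the polynomial ring over $\Lambda$ in $t$ and the entries of these data. Invert one of the finitely many minors which express surjectivity. Complete along the ideal $J$ generated by $t$ and the non-leading coefficients of the characteristic polynomials $\chi_i$ of the matrices. Finally, impose commutativity and the relations of $E$. We obtain a Noetherian ring $P$ with a surjection $E\otimes P[[x]]\to P^a$. Let $E_P'$ be its kernel and put
\[ D_P=(D\otimes P[[x]])/B(E_P',E_P'). \]
This module is killed by the $\chi_i(x_i)^2$, so it is finite over $P$, and it commutes with continuous base change. Let $I$ be its Fitting ideal of index $\lfloor\theta_{h-1}a\rfloor$, and write $\fa=(I:t^\infty)=(I:t^c)$.

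We claim that $\fa+J$ contains a non-zero element of $\Lambda$. Otherwise choose a prime containing $\fa+J$ which is closed in the generic fibre of $\Spec P/J$ over $\Lambda$. Through it passes a formal curve in $V(\fa)$ on which $t\ne0$. This curve gives a continuous $\Lambda$-homomorphism $P\to k[[\tau]]$ which kills $I$ but not $t$, where $k=\ol{\Frac\Lambda}$. Over $\ol{k((\tau))}$ we get a split quotient of dimension $a$ with $b>\theta_{h-1}a$. It is a direct sum of quotients of germs at primes of $R$ not containing $t$. Those germs are $\theta_{h-1}$-semistable, a contradiction.

Invert such an element of $\Lambda$. Each of our quotients comes from a continuous homomorphism $P\to k[t]/(t^l)$, under which $\fa$ now generates the unit ideal. So the Fitting ideal of $D_P\otimes k[t]/(t^l)$ contains $t^c$. If $l>c$, the cyclic summands of this module other than the $\lfloor\theta_{h-1}a\rfloor$ longest ones have total length at most $c$. If $l\le c$, its length is at most $c$ times the number of generators of $D_P$. This proves (\ref{thin}).
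\end{proof}

The \emph{rank} of a linear form $\lambda$ on $D$ is the rank of the bilinear form $\lambda B$ on $E$. The kernel of $\lambda B$ is a split submodule. We shall use a standard fact: along a family of symmetric forms of constant rank, the derivative vanishes on the kernel.

\begin{cor}\label{ranks}
Let $R$ be complete local of dimension $h\ge1$ with coefficient field $k$. Consider a system over $R$ which is good at the non-maximal primes. There is $C$ such that, for all $M$ and $\rho$, the forms $\lambda\in(D/\fm^MD)^*$ of rank $\rho$ make up a set of dimension at most $\theta_{h-1}\rho+C$.
\end{cor}
\begin{proof}
Take $t$ from proposition \ref{bounded} and stratify by the ranks of all the $t^j\lambda$. If $E'$ is the kernel of $\lambda B$, then $E^{(j)}$ is the kernel of $t^j\lambda B$. So a tangent vector to the stratum vanishes on every $t^jB(E^{(j)},E^{(j)})$. Now apply (\ref{slice}).
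\end{proof}

\begin{cor}\label{open}
Let $R$ be an admissible domain and $h\ge1$. Consider a system over $R$ which is good at the primes of height less than $h$. Its germ at each prime of height $h$ is $(2\theta_{h-1},C)$-bounded for some $C$. One can take $C=0$ at all but finitely many of these primes.
\end{cor}
\begin{proof}
The first claim follows from lemma \ref{ascent} and proposition \ref{bounded}. Let $\eta$ be a prime of height $i<h$. After inverting an element outside $\eta$, the ring $\Lambda=R/\eta$ is regular and the $\eta$-adic completion of $R$ is a quotient of some $\Lambda[[x]]$. Indeed, by the Jacobian criterion, generators of $\eta$ in the ambient regular ring are part of a coordinate system, and one takes Taylor expansions in them.

The geometric generic fibre over $\Lambda$ is the germ at $\eta$. We claim that the geometric fibres over a non-empty open subset of $\Spec\Lambda$ are $\theta_i$-semistable. Since $2\theta_{i-1}<\theta_i$, proposition \ref{bounded} bounds the colength of a violating submodule; for $i=0$ a bound is obvious. So violations are parametrized by finitely many projective $\Lambda$-schemes, and these have empty generic fibre.

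Let $\fp$ be a prime of height $h$ in this open set. Its germ, modulo $h-i$ regular parameters of $\Lambda_\fp$, is one of these fibres. So the germ is semistable for $2^{h-i}\theta_i\le2\theta_{h-1}$. We conclude by Noetherian induction.
\end{proof}

\section{Semistable models}\label{sec:models}

This section constructs the lattice on which the rest of the paper works. We begin with two facts on a finite graded module $M$ over $R[s_0,\dots,s_r]$, where $R$ is complete local with coefficient field $k$. Let $M'\subset M_\nu$ be an $R$-submodule of finite colength $c$.

First, suppose that $M$ is generated in degrees at most $\nu_1\le\nu$. Macaulay's bound on Hilbert functions gives
\begin{equation}\label{macaulay}
\dim M_{\nu+1}\Big/\sum_ls_lM'\le\Big(1+\frac r{\nu-\nu_1+1}\Big)c.
\end{equation}
Second, extend $k$ to $\ol{k(u_0,\dots,u_r)}$ and put $s=\sum u_ls_l$. Let $M'_j=(M':s^j)\subset M_{\nu-j}$. Let $\ol M'_j$ be its image in $(M/sM)_{\nu-j}$, and let $c_j$ be the colength of this image. Then $M'_J$ has colength $c-\sum_{j<J}c_j$, and
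\begin{equation}\label{green}
s_l\ol M'_{j+1}\subset\ol M'_j\quad\text{for all }l.
\end{equation}
To see (\ref{green}), differentiate the relation $s^{j+1}v\in M'$ with respect to $u_l$. This gives $(j+1)s_lv+s\,\partial v/\partial u_l\in M'_j$.

\begin{lemma}\label{small}
Let $M,G$ be finite graded $k[s_0,\dots,s_r]$-modules. Let $B:M\times M\to G$ be symmetric and bilinear, with $B(M_\mu,M_\nu)=G_{\mu+\nu}$ for large $\mu,\nu$. Fix $\rho$, and let $\nu$ be large. If $\lambda\in G_{2\nu}^*$ has rank $\rho$ on $M_\nu$ and $s$ is a general linear form, then there are binary forms $g_l(s_l,s)$ of degree $\rho$, monic in $s_l$, with $\lambda(g_lG_{2\nu-\rho})=0$.
\end{lemma}
\begin{proof}
Let $M^0\subset M_\nu$ be the kernel of $\lambda B$, and put $M'=\sum s_lM^0\subset M_{\nu+1}$. By (\ref{macaulay}), $M'$ has colength at most $2\rho$. Hence $c_j=0$ for some $j\le2\rho$, and (\ref{green}) gives $c_0=0$. So $M_{\nu+1}=sM_\nu+M'$ for general $s$. Express $s_l$ times a basis of $M_\nu/M^0$ by means of this equality. The determinant trick gives forms $g_l$ such that $g_lM_\nu$ lies in the submodule generated by $M^0$. Therefore $g_lB(M_\nu,M_{\nu-\rho})\subset B(M^0,M_\nu)\subset\ker\lambda$.
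\end{proof}

\begin{prop}\label{direct}
Let $R$ be an admissible domain. Let $Y\subset\PP^r_R$ be an integral closed subscheme dominating $\Spec R$, with generic fibre of dimension $m$. Let $(\cE,\cD)$ be a system on $Y$ which is good at the points of codimension at most $h$. Then for all large $\nu$ the modules
\[ E_\nu=H^0(Y,\cE(\nu)),\qquad D_{2\nu}=H^0(Y,\cD(2\nu)) \]
form a system whose germ at every prime $\fp$ with $\hgt\fp+m\le h$ is $\theta_{\hgt\fp+m}$-semistable.
\end{prop}
\begin{proof}
By Serre's theorem $B(E_\mu,E_\nu)=D_{\mu+\nu}$ for large $\mu,\nu$. We use induction on $h$, for all $R$ and $Y$, and put $\theta_{-1}=0$. So we only need to treat the primes with $\hgt\fp+m=h$.

\emph{First step: a bound independent of $\nu$.}
Let $H$ be the generic hyperplane section $s=0$ of $Y$, over $R\otimes\Q(u_0,\dots,u_r)$. It is integral or empty, and it is essentially smooth over $Y$. So the restricted system is good in codimension at most $h$. The element $s$ is a non-zero-divisor on $\cE$ and $\cD$. Apply the induction hypothesis to $H$ over its image. By the dimension formula, the direct images from $H$ in large degrees are $\theta_{h-1}$-semistable at the extension of every $\fp$ under consideration.

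Choose $\varepsilon>0$ with $\theta'=(2+2\varepsilon+\varepsilon^2)\theta_{h-1}<\theta_h$, and an integer $p\ge1/\varepsilon$. Choose $\nu_0$ so that, in degrees at least $\nu_0$, the induction hypothesis applies to $Y$ and to $H$, restriction of sections to $H$ is surjective, and the factor in (\ref{macaulay}) is at most $1+\varepsilon$. These choices do not depend on $\fp$.

Let $\nu\ge\nu_0+p$, and let $E'$ be a split submodule of colength $c$ in the germ of $E_\nu$ at $\fp$. Define $E'_j,\ol E'_j,c_j$ as above. Filter $D_{2(\nu-j)}$ by the multiples of $s$ and of $s^2$. In the middle quotient, $B(E'_j,E'_j)$ contributes $B(\ol E'_j,\ol E'_{j+1})$. By (\ref{green}) this contains $\sum s_lB(\ol E'_{j+1},\ol E'_{j+1})$. Hence
\[ b(E'_j)\le\theta_{h-1}c_j+(1+\varepsilon)\theta_{h-1}c_{j+1}+b(E'_{j+1}). \]
There is $J$ with $\nu_0\le\nu-J<\nu_0+p$ and $c_J\le\varepsilon c$. By corollary \ref{open}, applied with the sequence $(\theta_{i+m})_i$, the $p$ systems in these degrees are $(2\theta_{h-1},C_\fp)$-bounded at $\fp$, with $C_\fp=0$ for all but finitely many $\fp$. (If $\fp=0$ they have finite length.) Summing over $j<J$ gives
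\[ b(E')\le\theta'c+C_\fp. \]
It remains to treat one prime $\fp$ with $C_\fp>0$. For a submodule violating $\theta_h$-semistability, both $c$ and $b(E')$ are bounded by a constant $c_*$ independent of $\nu$.

\emph{Second step: submodules of bounded colength.}
We may work modulo $\fm^{2c_*}$, where $\fm$ is the maximal ideal of the germ. A form $\lambda$ vanishing on $B(E',E')$ has rank at most $2c_*$. Apply lemma \ref{small} to a basis of these forms, with the same $s$, and multiply the resulting binary forms. We get forms $g_l(s_l,s)$ of bounded degree, monic in $s_l$, whose multiples in $D_{2\nu}$ lie in $B(E',E')$.

The $g_l$ cut out a finite subscheme $Z$ of the reduction of $Y$ modulo $\fm^{2c_*}$, and $s$ is invertible on $Z$. The data $(s,g_l)$ vary in a family of finite type. So for $\nu$ beyond a bound independent of $E'$, the quotients of $E_\nu$ and $D_{2\nu}$ by the multiples of the $g_l$ are $\cE|_Z$ and $\cD|_Z$. Thus $b(E')$ can be computed on $Z$, where the image of $E'$ is a split subspace of codimension at most $c$. The points of $Z$ lie over points of $Y$ of codimension at most $h$. Lemma \ref{subspaces} gives $b(E')\le\theta_hc$.
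\end{proof}

\begin{prop}\label{monomial}
Let $Y$ be an integral regular excellent scheme with function field $F$. Let $f_1,\dots,f_N\in F^\times$ have divisors supported on a simple normal crossings divisor $\Delta$. Suppose that $\theta_0=1/N$. Then there are non-zero fractional ideals $\cE_i$ such that the system given by $B_i(z,w)=f_izw$ and $\cD=\sum f_i\cE_i^2$ is good at every point.
\end{prop}
\begin{proof}
We use only monomial fractional ideals, that is, finite sums of sheaves $\cO(\Gamma)$ with $\Gamma$ supported on $\Delta$. Units are squares in a strict henselization. So the germ at a point lying on exactly $h$ components of $\Delta$ comes by base change from a monomial system in $h$ variables, which depends only on these components. By lemma \ref{ascent} it suffices to make that system $\theta_h$-semistable.

Start with $\cE_i=\cO$. For $h=0$ we have $E=k^N$ and $D=k$. The only split subspace with $b=1$ is zero, so the system is $1/N$-semistable.

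Suppose the system is good at the points lying on fewer than $h$ components, and choose $h$ components which meet. The corresponding system over $k[[x_1,\dots,x_h]]$ is $(2\theta_{h-1},C)$-bounded by proposition \ref{bounded}. Hence $b-\theta_ha$ attains a maximum. The torus acts on the system: if $f_i=x^{v_i}$, then $\tau$ substitutes $\tau^2x$ for $x$ and also multiplies $E_i$ by $\tau^{v_i}$. By Borel's theorem the maximum is attained at a monomial submodule $E'$. Maximality says precisely that $(E',B(E',E'))$ is $\theta_h$-semistable.

Replace $\cE_i$ by the span of those of its monomials whose exponents along the $h$ components occur in $E'_i$. Since $E'$ has finite colength, nothing changes outside the intersection of these components. We treat the finitely many intersections in turn, and then increase $h$.
\end{proof}

\begin{thm}\label{model}
Let $A,F,n,m$ be as in theorem \ref{main}, with $n\ge1$. Let $f_1,\dots,f_N\in F^\times$ with $N>2^{n+m}$. There are non-zero finite $A$-submodules $E_i,D$ of $F$ which form a system for $B_i(z,w)=f_izw$, good at all primes of height less than $n$, for a sequence satisfying
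\[ \theta_{n-j}<2^{-j}\qquad(1\le j\le n). \]
\end{thm}
\begin{proof}
Since $2^{n+m-1}/N<1/2$, we can choose a sequence with $\theta_0=1/N$ and $\theta_{n+m-1}<1/2$. Resolution of singularities \cite{Te} gives a regular projective $A$-scheme $Y$ with function field $F$ as in proposition \ref{monomial}. Apply that proposition and then proposition \ref{direct}. Finally, shift the sequence by $m$.
\end{proof}

\section{The zeros of a semistable system}\label{sec:zeros}

From now on the ground field is $\C$. We first estimate the cohomology of the zero set of a quadratic map. We then deduce what we need on multiplicities, on connectivity and on rational curves.

Let $Q:E\to D$ be a polynomial map of degree at most two between finite dimensional vector spaces. Put $V=Q^{-1}(0)$ and $d=\dim E-\dim D$. A zero is \emph{regular} if $dQ$ is surjective there. Call $\lambda\in D^*$ \emph{critical} if $\lambda Q$ has a critical point; this always holds if $Q$ is homogeneous. The rank of $\lambda$ is the rank of the quadratic part of $\lambda Q$.

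Let $D_0$ be a quotient of $D$, and put $s=\dim D-\dim D_0$. Let $V_0$ be the zero set of $E\to D_0$. Let $\cL_\rho$ be the set of critical $\lambda\notin D_0^*$ of rank $\rho$, and put
\[ \ex=\max_\rho\,(2\dim\cL_\rho-\rho). \]

\begin{lemma}\label{gysin}
The Gysin map $H^i_c(V,\Z)\to H_c^{i+2s}(V_0,\Z)$, defined by the $s$ equations of $V$ in $V_0$, is bijective for $i>2d+\ex$.
\end{lemma}
\begin{proof}
Let $X=\{(z,\lambda)\in E\times D^*:{\rm Re}\,\lambda Q(z)\ge0\}$, and let $X_0$ be the part where $\lambda\in D_0^*$. A closed half-space has no cohomology with compact support. Projecting to $E$ therefore gives
\[ H_c^*(X)=H_c^*(V\times D^*),\qquad H_c^*(X_0)=H_c^*(V_0\times D_0^*). \]
Under these isomorphisms, restriction from $X$ to $X_0$ is the Gysin map up to sign. Indeed, by proper base change it is induced by a morphism $\Z_{\{0\}}[-2s]\to\Z_{\C^s}$, obtained from the same construction for the identity of $\C^s$ and $D_0=0$. This morphism is a generator, because in that case $X\setminus X_0$ fibres over $\{\lambda\ne0\}$ in half-spaces.

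Now project $X\setminus X_0$ to $D^*$. If $\lambda$ is not critical, the fibre is a product with a closed half-line and contributes nothing. If $\lambda\in\cL_\rho$, the fibre has the form
\[ \{(v,w)\in\R^\rho\times\R^\rho:|w|^2\le|v|^2+c\}\times\C^{\dim E-\rho}. \]
Forgetting $w$ is a proper map with convex fibres. So $H_c^*$ of this set vanishes above degree $2\dim E-\rho$. Hence $H_c^*(X\setminus X_0)$ vanishes above degree $2\dim E+\ex$, and the lemma follows.
\end{proof}

\begin{cor}\label{count}
\begin{enumerate}
\item Let $D_0=0$. Then $\dim V\le d+\max(0,\ex/2)$. If $\ex<0$, then $V$ is irreducible of dimension $d$ and its regular zeros are dense.
\item Let $Q$ be homogeneous of degree two, let $D_0$ be arbitrary, and suppose that $\ex<0$. Then $dQ$ has corank at most $2\dim D_0$ at some point of $V$.
\end{enumerate}
\end{cor}
\begin{proof}
The top group $H_c^*$ of a variety is free on its components of maximal dimension. On these groups the Gysin map is given by intersection multiplicities \cite[\S19.2]{Fu}. This proves (1): if $\ex<0$, there is one component, and it has multiplicity one.

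For (2), let $d_0=\dim V_0\ge d+s$. The lemma shows that $\dim V=d_0-s$. Let $X_\alpha$ and $X'_\beta$ be the components of maximal dimension of $V_0$ and $V$. The matrix $(m_{\alpha\beta})$ of multiplicities has non-negative entries, and by the lemma it is invertible over $\Z$. B\'ezout's theorem gives
\[ \sum_\beta m_{\alpha\beta}\,2^{-s}\deg X'_\beta=\deg X_\alpha. \]
By invertibility the positive numbers $2^{-s}\deg X'_\beta$ are integers. Hence $m_{\alpha\beta}\le\deg X_\alpha\le2^{\dim D_0}$.

Choose $\alpha,\beta$ with $m_{\alpha\beta}>0$. Let $\kappa$ be the corank of the differentials of the $s$ equations at the generic point of $X'_\beta$. After an invertible change of these equations over the local ring of that point, $\kappa$ of them lie in the square of the maximal ideal. So $m_{\alpha\beta}\ge2^\kappa$ by \cite[\S12.4]{Fu}. Thus $\kappa\le\dim D_0$, and the corank of $dQ$ is at most $\kappa+\dim D_0$.
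\end{proof}

For the rest of the section $(E,D)$ is a $\theta$-semistable system over $\C$ with $D\ne0$. We write $V$ for the zero set of $q$ and $V^{\rm reg}$ for the set of regular zeros.

\begin{prop}\label{connected}
Suppose that $\theta<2^{-j}$ with $j\ge1$. Then $V$ is an irreducible complete intersection, $V\setminus V^{\rm reg}$ has codimension at least $2^j$ in $V$, and $V^{\rm reg}$ is $(j-1)$-connected.
\end{prop}
\begin{proof}
Let $E'$ be a split subspace of codimension $a$. Consider the set of $\lambda$ of rank $\rho$ on $E'$. A tangent vector to it vanishes on $B(E'',E'')$, where $E''\subset E'$ is the kernel. So this set has dimension at most $\theta(a+\rho)$. By corollary \ref{count}(1),
\[ \dim(V\cap E')\le d-a+\theta a. \]
For $a=0$ only $\lambda=0$ has rank zero. So $\ex<0$, and $V$ is irreducible of dimension $d$.

A non-regular zero lies in the kernel of some $\lambda\ne0$. The lines spanned by forms of rank $\rho$ depend on at most $\theta\rho-1$ parameters; in particular $\rho\ge1/\theta$. So the non-regular zeros have codimension
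\[ c\ge\min_{\rho\ge1/\theta}\big((1-2\theta)\rho+1\big)=1/\theta-1>2^j-1. \]
A general linear section of $V$ of dimension $c$ is a complete intersection cone with an isolated singularity. Its link is $(c-2)$-connected \cite{Ha1}. By the Lefschetz theorem for the smooth quasi-projective variety $\PP(V^{\rm reg})$, cf.\ \cite[II.1.2]{GM}, the same holds for $V^{\rm reg}$. Finally, $c-2\ge j-1$.
\end{proof}

For $z\in V^{\rm reg}$ and $e\ge1$, let $V_e(z)$ be the scheme of those $\omega=(\omega_1,\dots,\omega_e)\in E^e$ for which
\[ q(z+\tau\omega_1+\dots+\tau^e\omega_e)=0 \]
identically in $\tau$. Its equations are the coefficients of $\tau,\dots,\tau^{2e}$. They are homogeneous if $\omega_i$ is given weight $i$.

\begin{prop}\label{curves}
Suppose that $\theta<1/4$ and that $e$ is large. Then $V_e(z)$ is an integral complete intersection. For a regular point $\omega$, the vector $\omega_e$ and all the vectors $z+\sum\tau^i\omega_i$ lie in $V^{\rm reg}$. The components $\omega_1$ of the points of any dense open subset span $\ker B(z,\cdot)$.
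\end{prop}
\begin{proof}
The quadratic part of the equations is the system $(E[\tau]_{\le e-1},D[\tau]_{\le2e-2})$. We first check that it is $2\theta$-semistable. By Borel's theorem it suffices to test subspaces stable under affine substitutions in $\tau$. These have the form $\bigoplus E'_i\tau^i$ with $E'_0\supset E'_1\supset\cdots$, and their products contain $B(E'_i,E'_i)$ in degrees $2i$ and $2i-1$. This gives the claim.

Write a linear form on the equations as $\lambda=(\lambda_1,\lambda')$, where $\lambda_1$ corresponds to the coefficient of $\tau$. The $\lambda'$ of rank $\rho$ depend on at most $2\theta\rho$ parameters. So $2\dim\cL_\rho<\rho$ for $\rho\ge\rho_0$, where $\rho_0$ does not depend on $e$. We show that a critical $\lambda$ of rank $\rho<\rho_0$ is determined by $\lambda'$. This gives $\ex<0$, and the first assertion then follows from corollary \ref{count}(1).

By lemma \ref{small} there is a polynomial $g\ne0$ of degree at most $\rho$, depending only on $\lambda'$, such that $\lambda$ kills $\tau^2gD[\tau]_{\le2e-2-\rho}$. Write $\tau^2g=\tau^pg_1$ with $g_1(0)\ne0$. Let $\zeta=z+\sum\tau^i\omega_i$ be a critical point, so that $\lambda B(\zeta,\tau w)=0$ whenever $\deg w<e$. Let $v\in D$. Since $z$ is regular, there is $w$ of degree less than $p$ with $B(\zeta,\tau w)\equiv\tau v$ modulo $\tau^p$. Multiplying by $g_1$ gives $\lambda(\tau g_1v)=0$, because $e$ is large. This equation expresses $\lambda_1(v)$ in terms of $\lambda'$.

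Suppose that $\omega_e$, or the value of the curve at some $\tau_0\ne0$, is a non-regular zero. Take the leading coefficient, or evaluate at $\tau_0$, and apply a suitable linear form on $D$. The resulting non-zero form kills the differential of the equations, so $\omega$ is not regular. Finally, $V_e(z)$ is reduced, and its only equations of weight one are $B(z,\omega_1)=0$. This proves the last assertion.
\end{proof}

\section{The Oka property}\label{sec:oka}

In this section $T$ is a complex manifold, and $(E,D)$ is a system of vector bundles on $T$ whose fibres are $\theta$-semistable with $\theta<1/4$. The regular zeros form a submersion $\pi:Z\to T$. We show that liftings to $Z$ satisfy the Oka principle.

Maps on a compact set are understood to be holomorphic near it. Let $\Omega$ be a compact convex subset of some $\C^p$ and let $z:\Omega\to Z$ be a map. A \emph{spray} over $z$ is a holomorphic map $G:\Omega\times U\to Z$, where $U$ is a neighborhood of $0$ in a vector space, such that $G(\cdot,0)=z$ and $\pi G=\pi z$. It is \emph{entire} if $U$ is the whole space. It is \emph{dominating} if each $G(y,\cdot)$ is a submersion into the fibre at $0$.

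\begin{lemma}\label{sprays}
There are finitely many entire sprays over $z$, each in one variable, whose derivatives at $0$ span the vertical tangent space at every point of $\Omega$.
\end{lemma}
\begin{proof}
By compactness it suffices to span at one point $y_0\in\Omega$. Trivialize the bundles over $\Omega$. We compute in $\cO(\Omega)[1/c]$ with $c(y_0)\ne0$, and replace $c$ by a multiple with this property whenever needed.

\emph{Conjugate curves.}
Take $e$ as in proposition \ref{curves} for $z(y_0)$, and choose a weighted homogeneous system of parameters of $V_e(z(y_0))$. It defines a finite morphism from $V_e(z)$ to an affine space over $\cO(\Omega)[1/c]$. For a suitable $c$, the preimage of a general constant point is finite \'etale, of the form $\cO(\Omega)[1/c][\sigma]/(g)$ with $g$ monic of degree $\delta$. So we obtain vector polynomials $\omega_i(\sigma)$ of degree less than $\delta$ which satisfy the equations of $V_e(z)$ modulo $g$. At $y_0$, their values at the roots $\sigma_1,\dots,\sigma_\delta$ of $g$ are general, hence regular, points. We may rescale each of these points independently by the weighted action of $\C^\times$.

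\emph{Smoothing.}
Put $\omega_0=z$, and divide by $g$:
\[ \sum_{i+j=l}B(\omega_i,\omega_j)=R_l+gS_l,\qquad\deg R_l<\delta. \]
Then $S_1=S_{2e+1}=0$. The polynomial $\zeta=\sum_i\varepsilon^ig^{e-i}\omega_i$ satisfies
\[ q(\zeta)=\sum_{l=1}^{2e}\varepsilon^lg^{2e-l}(R_l+\varepsilon S_{l+1}). \]
Consider the equations $R_l+\varepsilon S_{l+1}=0$ in the coefficients of $\omega_1,\dots,\omega_e$. We have a solution for $\varepsilon=0$, at which the Jacobian is surjective at $y_0$. Invert a maximal minor, and let only the corresponding unknowns vary, by $v$. The equations become
\[ v+\varepsilon v_0+(\text{terms of order at least two in }v,\varepsilon)=0. \]
Substitute $v=c^\kappa v'$ and $\varepsilon=c^{2\kappa}\varepsilon'$ with $\kappa$ large, and divide by $c^\kappa$. All coefficients are now holomorphic on $\Omega$. The implicit function theorem gives a solution for each small constant $\varepsilon'$.

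Let $\varepsilon'\ne0$ be small. The polynomial $\zeta$ has degree $e\delta$ and leading coefficient $z$. We claim that at $y_0$ all its values are regular zeros. Indeed, let $\varepsilon'\to0$, and let $\sigma$ and $\varepsilon/g(\sigma)$ converge in $\PP^1$. Then $\zeta(\sigma)$, divided by $g^e$ or by $\varepsilon^e$, converges to $z$, to some $z+\sum\tau^i\omega_i(\sigma_l)$, or to some $\omega_e(\sigma_l)$. All these limits are regular by proposition \ref{curves}. Since $\PP^1$ is proper, after enlarging $c$ the values of $\zeta$ are regular wherever $c\ne0$.

\emph{The spray.}
Put $\zeta^*(s)=s^{e\delta}\zeta(1/s)$. For large $\kappa'$ the map $s\mapsto\zeta^*(c^{\kappa'}s)$ is holomorphic on $\Omega\times\C$ and equals $z$ where $c=0$. So it is an entire spray. Modulo $z$, its derivative at $y_0$ is a non-zero multiple of
\[ \sum_l\omega_1(\sigma_l)/g'(\sigma_l). \]
By rescaling and taking $\varepsilon'$ small, we make this as close as we like to any linear combination of the original vectors $\omega_1(\sigma_l)$. By proposition \ref{curves} the sprays so obtained, together with $s\mapsto\exp(s)z$, span $\ker B(z(y_0),\cdot)$.
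\end{proof}

\begin{prop}\label{oka}
Let $X$ be a reduced Stein space and $X\to T$ a holomorphic map. Let $z:X\to Z$ be a continuous lifting which is holomorphic near an $\cO(X)$-convex compact set. Then $z$ can be approximated on that set by holomorphic liftings $X\to Z$.
\end{prop}
\begin{proof}
By \cite[Theorem 1.3]{Ku}, this holds for any holomorphic submersion such that every map from a compact convex set $\Omega$ to $Z$ has a dominating entire spray. We deduce this condition from lemma \ref{sprays} by Kusakabe's gluing method.

Call two liftings over $\Omega$ \emph{linked} if they are the values at $0$ and $1$ of an entire spray in one variable. Given $z$, choose a spray $G$ over it which is fibrewise biholomorphic near $0$. Apply lemma \ref{sprays} to $G$, on the product of $\Omega$ with a closed ball. For small parameters the resulting sprays can be composed in the coordinates given by $G$, and the composition is dominating. So every lifting near $z$ is joined to $z$ by a chain of linked liftings near $z$. Hence any path of liftings, defined on a fixed neighborhood of $\Omega$, can be replaced by a chain of linked liftings close to it.

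Next let $\Pi\subset\C$ be a closed rectangle, and let $z:\Omega\times\Pi\to Z$ be a map whose projection to $T$ does not depend on $s\in\Pi$. We claim that $z$ can be approximated by liftings over $\Omega\times\Pi'$, where $\Pi'$ is any prolongation of $\Pi$ to the right. Enlarge $\Pi$ slightly and choose a dominating spray $G_0$ over $z$. Contracting $\Pi$ to a point gives a path of dominating sprays, ending with one independent of $s$. Replace this path by a chain $G_0,\dots,G_p$ of dominating sprays with links $H_1,\dots,H_p$.

Choose $p$ disjoint vertical strips in the added part of $\Pi$, ordered from left to right. By Runge's theorem there is a polynomial $\sigma_i(s)$ which, on $\Pi$, is close to $0$ to the left of the $i$th strip and close to $1$ to its right. Substitute $\sigma_i(s)$ for the parameter of $H_i$. The result is arbitrarily close to $G_{i-1}$ on the left of the strip and to $G_i$ on the right. The gluing lemma for sprays \cite[Proposition 5.9.2]{Fo} joins these maps between consecutive strips, and joins the last one to $G_p$. This proves the claim.

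Apply the claim to $G$, in each of the four directions and in each spray variable in turn, with summable errors. In the limit we obtain an entire map close to $G$ near $0$. A small holomorphic translation of the spray variables makes it a dominating entire spray over $z$.
\end{proof}

\section{The isotropy theorem}\label{sec:global}

We now prove theorem \ref{main}. We first record a version of Tougeron's implicit function theorem. We then construct a zero near finitely many points, near a curve, and near the strata of higher dimension.

\begin{lemma}\label{tougeron}
Consider a system of coherent sheaves near a compact Stein set $K'$. Let $\fc,J$ be coherent ideals, with $J$ vanishing on $K'$. Let $z$ be a section of $E$ with $\fc D\subset B(z,E)$ and $q(z)\in J\fc^2D$. Then near $K'$ there is a section $w$ of $J\fc E$ with $q(z+w)=0$ and $\fc D\subset B(z+w,E)$.
\end{lemma}
\begin{proof}
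Choose generators $c_\alpha$ of $\fc$ and $d_l$ of $D$, and sections $e_{\beta l}$ with $2B(z,e_{\beta l})=c_\beta d_l$. Write $q(z)=\sum p_{\alpha\beta l}c_\alpha c_\beta d_l$ with $p_{\alpha\beta l}\in J$. For $w=\sum y_{\alpha\beta l}c_\alpha e_{\beta l}$ we have
\[ q(z+w)=\sum c_\alpha c_\beta d_l\,\big(p_{\alpha\beta l}+y_{\alpha\beta l}+Q_{\alpha\beta l}(y)\big), \]
where the $Q_{\alpha\beta l}$ are quadratic forms with holomorphic coefficients. The implicit function theorem makes all the brackets vanish, with $y\in J$. The last assertion follows from Nakayama's lemma.
\end{proof}

\begin{proof}[Proof of theorem \ref{main}]
A regular projective model of $F$ has a closed point of codimension $n+m$. So $F$ has a valuation with value group $\Z^{n+m}$. A diagonal form whose coefficients have pairwise distinct values modulo $2$ is anisotropic. Hence $u(F)\ge2^{n+m}$.

For the converse we may assume $n\ge1$, by the theorem of Tsen and Lang. Let $q$ be a non-degenerate diagonal form over $F$ in $N>2^{n+m}$ variables. Let $(E,D)$ be the system of theorem \ref{model}. Write $A=\cO_S(K)$. We shrink the Stein space $S$ around $K$ whenever needed.

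\emph{The strata.}
We choose reduced analytic subsets
\[ S=S_n\supset S_{n-1}\supset\dots\supset S_0,\qquad S_{j-1}=S_j\cap\{g_j=0\},\quad g_j\in A, \]
with $S_j$ empty or of pure dimension $j$. For $j\ge1$ we require the following of $T_j=S_j\setminus S_{j-1}$. It is smooth; the $E_i$ and $D$ restrict to vector bundles on it; the fibres of the system are $\theta_{n-j}$-semistable; and their regular zeros form a topological fibre bundle $Z_j\to T_j$. Each condition holds on a dense Zariski open subset of $S_j$. For semistability this follows from goodness at the generic points. For the last condition it follows from generic topological triviality \cite{Ve}, applied to the universal family of quadratic maps. So the $g_j$ can be chosen by descending induction. Since $\theta_{n-j}<2^{-j}$, proposition \ref{connected} applies to the fibres over $T_j$.

\emph{First step: the points.}
Let $x\in S_0$, with maximal ideal $\fm$. Consider $q:E/\fm^ME\to D/\fm^MD$. Since $\theta_{n-1}<1/2$, corollary \ref{ranks} gives $\rho_0$, independent of $M$, such that the forms of rank $\rho\ge\rho_0$ make up a set of dimension less than $\rho/2$. A form of rank less than $\rho_0$ has $\fm^{\rho_0}E$ in its kernel, so it vanishes on $\fm^{\rho_0}D$. Thus $\ex<0$ for $D_0=D/\fm^{\rho_0}D$.

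Put $c=2\dim D_0$ and take $M>\max(\rho_0,2c)$. Corollary \ref{count}(2) gives $z\in E_x$ such that $q(z)\in\fm^MD$ and $B(z,E)+\fm^MD$ has colength at most $c$. By Nakayama's lemma $\fm^cD\subset B(z,E)$. By lemma \ref{tougeron} we can arrange that $q(z)=0$ as well. Call this germ $z_x$.

Let $I_j$ be the ideal of $S_j$. Put $\fc=I_0^c$, with $c\ge1$ large enough for all $x\in S_0$. A \emph{solution along $S_j$} is a section $z$ of $E$ near $S_j\cap K$ with $q(z)=0$ and $\fc D\subset B(z,E)$. We have found one along $S_0$. By Cartan's theorem B and lemma \ref{tougeron}, a solution along $S_j$ exists as soon as we have
\begin{equation}\label{enough}
\begin{array}{c}\text{a section of }E/I_j\fc^2E\text{ with local liftings }z\\ \text{satisfying }q(z)\in I_j\fc^2D\text{ and }\fc D\subset B(z,E).\end{array}
\end{equation}
Over $T_j$ such a section is just a section of $Z_j$.

\emph{Second step: the curve.}
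We obtain (\ref{enough}) for $j=1$ after a finite covering of odd degree. Let $C$ be the normalization of $S_1$, and call its points over $S_0$ special. Let $\ol E$ be the pull-back of $E$ to $C$, modulo torsion. Take the closure of $\PP(Z_1)$ in $\PP(\ol E)$. Near each special point, $z_x$ defines a section of it. Blow up repeatedly the point where this section meets the special fibre. By N\'eron's smoothening process, the morphism to $C$ eventually becomes smooth there. Continue until every local section through the last exceptional divisor agrees with $[z_x]$ to a prescribed high order.

Call the result $X$. Let $X^\circ$ be the union of $\PP(Z_1)$ and the parts of these last divisors where $X\to C$ is smooth. Cut $X$ down to relative dimension one by general hypersurfaces of large degree. Since the non-regular zeros have codimension at least two, the general fibre is a smooth connected curve in $X^\circ$. Moreover every fibre is smooth at some point of $X^\circ$: for a given fibre this fails only in codimension at least two in the space of hypersurfaces, and $C$ has dimension one.

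Resolve the horizontal part of this surface. In each fibre keep one reduced component meeting $X^\circ$, and contract the others, whose intersection form is negative definite. Over a relatively compact part of $C$ we get a normal surface $p:\Sigma\to C$, proper over $C$, with irreducible and generically reduced fibres. Outside a finite set, $\Sigma$ maps to $X^\circ$.

We have $R^2p_*\Z=\Z$. Since $C$ is an open Riemann surface, the Leray spectral sequence gives a class in $H^2(\Sigma,\Z)$ of degree one on the fibres, and it gives $H^2(\Sigma,\cO)=0$. So $\Sigma$ has a line bundle of degree one on the fibres. Its power of a large odd exponent $\delta$ is relatively very ample. A general section of this power defines a smooth curve $C'$ of degree $\delta$ over $C$, which misses the finite set and is \'etale over the special points.

Line bundles on $C'$ are trivial, and jets can be prescribed at finitely many points. So $C'\to X^\circ$ lifts to a section of $\ol E$ with values in $Z_1$ off the special points, which agrees with $z_x$ to high order on every sheet over them. Glue the $\delta$ sheets over the different branches at each $x\in S_0$. This gives a finite flat covering $S'_1\to S_1$ of degree $\delta$, trivial near $S_0$.

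The image of $E_x$ has finite colength in the direct image of $\ol E$. So on each sheet near $x$ our section comes from a germ $z'\equiv z_x$ modulo $\fm^lE$, with $l$ as large as we wish. The class of $q(z')$ in $D/I_1\fc^2D$ is supported at $x$ and lies in $\fm^l$ times this module. For large $l$ it vanishes, by the Artin--Rees lemma. Thus (\ref{enough}) holds on $S'_1$.

It remains to extend the covering to $S$. Its fibres are curvilinear, and two general functions embed $S'_1$ in $S_1\times\C^2$. We get a map from $S_1$ to the manifold of curvilinear subschemes of length $\delta$ in $\C^2$. This manifold is covered by the linear translates of the Zariski open chart
\[ \{P(v)=0,\ w=R(v)\}\cong\C^{2\delta},\qquad P\text{ monic of degree }\delta,\quad\deg R<\delta. \]
So it is simply connected and is an Oka manifold \cite[\S6.4]{Fo}. As $S_1$ has the homotopy type of a graph, the map is null-homotopic. By the Oka principle with interpolation it extends holomorphically to $S$.

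We obtain a finite flat covering $S'\to S$ of degree $\delta$ which extends $S'_1$. The preimage of $K$ is again an analytic subset of a closed polydisk. From now on $S,K,S_j$ denote the reduced preimages, and $E,D,\fc$ their pull-backs. We keep the notation $Z_j\to T_j$ for the original submersions. We have a solution along $S_1$.

\emph{Third step: strata of dimension $j\ge2$.}
Let $z$ be a solution along $S_{j-1}$, and put $g=g_j$. Choose generators $v_1,\dots,v_p$ of $\ker B(z,\cdot)$ near $S_{j-1}\cap K$, and $l\ge1$ with $g^l\in\fc^2$. Apply lemma \ref{tougeron} to $z+g^l\sum u_iv_i$, with parameters $u\in\C^p$ and $J=g^l(u)^2$. We get solutions
\[ z(x,u)=z(x)+g^l\sum u_iv_i(x)+O(|u|^2) \]
along $S_{j-1}$, for $u$ in a ball $\BB$. Near $S_{j-1}$ they form a dominating spray with values in $Z_j$ over the Stein space $T=S_j\setminus S_{j-1}$.

Fix a small $r>0$ and a polydisk $\DD$ slightly larger than the one containing $K$. The collar $T\cap\ol\DD\cap\{r\le|g|\le2r\}$ is compact and $\cO(T)$-convex. Up to homotopy, $T$ is obtained from a small Runge neighborhood of the collar by attaching cells of dimension at most $j$, cf.\ \cite{Ha2}. The fibres of $Z_j$ are $(j-1)$-connected. So $z(x,u)$ extends from a neighborhood of the collar to a continuous lifting over $T\times\BB$. Since $\theta_{n-j}<1/4$, proposition \ref{oka} applies. It gives a holomorphic lifting $z'$ over $T\times\BB$ which is arbitrarily close to $z$ on a fixed neighborhood of the collar, times a smaller ball.

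We glue $z$ and $z'$ by Laurent expansion, as in Tate's proof of acyclicity. Since $z$ is dominating, $z(x,u)=z'(x,\gamma(x,u))$ near the collar, with $\gamma(x,u)$ close to $u$. By Cartan's theorem B and the open mapping theorem we can write
\[ \gamma(x,u)=u+\varphi(x,g(x),u), \]
where $\varphi$ is holomorphic and arbitrarily small on $\DD\times\{r<|y|<2r\}\times\BB'$, for a fixed smaller ball $\BB'$. Let $\Pi_+$ be the projection onto the non-negative powers of $y$. It is a bounded operator on bounded holomorphic functions. By the contraction principle there is a small solution $\alpha(x,y)$ of
\[ \alpha=-\Pi_+\varphi(x,y,\alpha). \]
Then $\alpha$ is holomorphic for $|y|<2r$, and $\beta=\alpha+\varphi(x,y,\alpha)$ is holomorphic and small for $|y|>r$. The sections
\[ z\big(x,\alpha(x,g(x))\big)\qquad\text{and}\qquad z'\big(x,\beta(x,g(x))\big) \]
agree on $S_j\cap\{r<|g|<2r\}$. The first is a solution along $S_{j-1}$, and the second has values in $Z_j$. Together they give (\ref{enough}), and hence a solution along $S_j$.

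\emph{Conclusion.}
For $j=n$ we have a section $z$ over the whole covering, with $q(z)=0$ and with $B(z,E)=D$ at its generic points. Let $A'$ be the finite flat $A$-algebra of rank $\delta$ which defines the covering. Since $\delta$ is odd, $A'\otimes_AF$ has a residue field $F'$ of odd degree over $F$. The inclusions $E_i,D\subset F$ send $z$ to a zero of $q$ in $(F')^N$. This zero is non-trivial, because $B(z,E)$ contains a non-zero element of $F'$. By Springer's theorem on extensions of odd degree, $q$ is isotropic over $F$.
\end{proof}

\section{Addendum: applications}

We end with a form of the theorem which does not mention dagger affinoid algebras.

\begin{cor}
Let $K$ be a connected compact subset of a normal complex space of dimension $n$, having a basis of Stein neighborhoods. The field of germs of meromorphic functions along $K$ has $u$-invariant $2^n$.
\end{cor}
\begin{proof}
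The field is $\Frac\cO(K)$. After clearing denominators, the coefficients of a form are holomorphic near an analytic polyhedron containing $K$. The algebra of this polyhedron is dagger affinoid. Its image in $\cO(K)$ is a dagger affinoid domain of dimension at most $n$, so theorem \ref{main} gives the upper bound. For the lower bound, choose a system of parameters in $\cO(K)$ at a point $x\in K$. Extend the lexicographic valuation of $\C\{t_1,\dots,t_n\}$ to its finite extension $\cO_x$. The restriction to $\Frac\cO(K)$ has value group isomorphic to $\Z^n$.
\end{proof}

In particular, let $f_1,\dots,f_N$ be holomorphic functions on a connected Stein manifold of dimension $n$, with $N>2^n$. Then $\sum f_iz_i^2=0$ has a non-trivial holomorphic solution on a neighborhood of any compact subset. The corollary also applies to complex-valued meromorphic functions on a compact connected real analytic manifold, since such a manifold is a compact Stein subset of its complexification.

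\begin{rmk}
We have not proved Lang's property $C_n$ for forms of higher degree. Nor do we treat the meromorphic functions on a non-compact Stein space: compactness is used for the exponent $\nu$ in proposition \ref{direct} and for the degree $\delta$ of the covering. The global part of the proof is archimedean, and we make no claim over non-archimedean fields.
\end{rmk}

\end{document}
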